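\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear,round]{natbib}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\sloppy

\title{Strong admissibility and inadmissibility\\
of the usual confidence set for a normal mean:\\
The unknown-variance case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We decide the admissibility of the standard confidence set for $p$
coefficients of a Gaussian linear regression model with unknown variance,
for every $p$, every confidence level and every number of residual degrees
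of freedom. For $p\leq 2$ the set is strongly admissible in the sense of
\cite{Jos69}, which answers a question of \cite{LK17}. It is enough to
compare coverage probabilities at one value of the variance and expected
volumes at one other value, and the ratio of these two values cannot be
reduced. For $p\geq 3$ the set is inadmissible: recentering it at a
positive-part James--Stein estimator, with the shrinkage constant in an
explicit range, increases the coverage probability at every parameter point.
\end{abstract}

\section{Introduction and overview}
\label{S1}

The $t$-interval and the $F$-ellipsoid are the confidence sets that are
routinely reported for the coefficients of a Gaussian linear model. Can they
be improved upon? The answer might depend on how the size of a confidence
set is measured. \cite{Jos69} calls a procedure \emph{admissible} if no
essentially different procedure has at least the same coverage probability at
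every parameter point and at most the same volume at almost every sample
point. He calls it \emph{strongly admissible} if this remains true when only
\emph{expected} volumes are compared. The second notion allows many more
competitors, since a set may then be large for some samples and small for
others. We show that the standard confidence set for $p$ coefficients is
strongly admissible if $p\leq 2$, and that it is not even admissible if
$p\geq 3$; see Theorem~\ref{t3}.

When the variance is known, this dichotomy is classical. \cite{Jos69} treated
$p\leq 2$. For $p\geq 3$, inadmissibility was anticipated by \cite{Ste62} and
proved by \cite{Bro66} and \cite{Jos67}. \cite{HC82,HC84} then showed that the
standard ball is dominated by the ball of the same radius around a
positive-part James--Stein estimator, and \cite{Shi89} found improvements
with smaller volume.

When the variance is unknown, both halves of the dichotomy have been
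incomplete. For $p=1$, \cite{KGL10} proved strong admissibility within a
particular class of intervals. The closest result to ours is due to
\cite{LK17}, who proved admissibility for $p\leq 2$ among all randomized
procedures. Their theorem even allows competitors whose expected volume is
only controlled conditionally on the variance estimator. They ask whether
the conditioning can be dropped (Remark~3.5 of the arXiv version), and
Theorem~\ref{t1} shows that it can. For $p\geq 3$, domination by recentered
sets is supported by numerical and asymptotic work, including
\cite{CH87}, \cite{ChH88}, \cite{HU94} and \cite{AK17}. A proof for finite
samples and all parameter values has, to our knowledge, been missing; the
problem is described as open by \citet[p.~205]{Sal06} and by \cite{LK17}, and
it is discussed in the survey of \cite{CH12}. Theorem~\ref{t2} gives such a
proof.

These results bear on inference after model selection or shrinkage. Suppose
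that a confidence set for one or two coefficients is valid, in that its
coverage probability never falls below the nominal level, and that it differs
from the standard set with positive probability. Then, for \emph{every} value
of the error variance, there is a coefficient vector at which its expected
volume exceeds that of the standard set. For three or more coefficients, on
the other hand, coverage probability and expected volume can both be improved
strictly and everywhere; see Proposition~\ref{both}.

Section~\ref{S2} states the results and reduces those for $p\leq 2$ to
Proposition~\ref{core}, which is proved in Section~\ref{S3}. The case
$p\geq 3$ is treated in Section~\ref{S4}. These two sections give the main
line of argument and rely on one lemma each. The lemmas are proved in
Appendices~\ref{AA} and~\ref{AB}, the two complementary propositions are proved
in Appendix~\ref{AC}, and Appendix~\ref{AD} contains an auxiliary result.

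\section{Main results}
\label{S2}

\subsection{The location-scale model}
\label{S2.1}

Let $p\geq 1$ and $m\geq 1$ be integers. We observe $x\sim N(\mu,\sigma^2I_p)$
and, independently, $s\sim\sigma^2\chi^2_m$, where $\mu\in\R^p$ and
$\sigma^2>0$ are unknown. Expectations are written as $E_{\mu,\sigma^2}$. As in
\cite{Jos69} and \cite{LK17}, a confidence procedure is a measurable map
$\phi:\R^p\times(0,\infty)\times\R^p\to[0,1]$, with $\phi(x,s,\mu)$ being the
probability that $\mu$ is included when $(x,s)$ is observed. Its coverage
probability is $E_{\mu,\sigma^2}[\phi(x,s,\mu)]$, and its volume is
$\upsilon(\phi(x,s,\cdot))=\int\phi(x,s,\mu)\,d\mu$. Throughout, $c>0$ is
arbitrary but fixed,
$$
k\;=\;c/m,
$$
and the standard procedure $\phi_0$ is the indicator of $\|x-\mu\|^2<ks$.

\begin{theorem}\label{t1}
Fix $p\in\{1,2\}$, $m\geq 1$ and $\tau^2>0$. Suppose that a confidence
procedure $\phi_1$ satisfies
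\begin{align}
E_{\mu,\tau^2/(1+k)}\big[\upsilon(\phi_1(x,s,\cdot))\big]
&\;\leq\;
E_{\mu,\tau^2/(1+k)}\big[\upsilon(\phi_0(x,s,\cdot))\big],
\label{t1.1}\\
E_{\mu,\tau^2}\big[\phi_1(x,s,\mu)\big]
&\;\geq\;
E_{\mu,\tau^2}\big[\phi_0(x,s,\mu)\big]
\label{t1.2}
\end{align}
for all $\mu\in\R^p$. Then $\phi_1=\phi_0$ almost everywhere. In particular,
$\phi_0$ is strongly admissible.
\end{theorem}

\begin{remark}
Theorem~2.1 of \cite{LK17} has the same conclusion. It assumes, for all
$\mu$ and all $\sigma^2$, the coverage inequality together with the volume
inequality conditional on $s$. Taking expectations shows that these
assumptions imply \eqref{t1.1} and \eqref{t1.2}, so that their theorem is
contained in Theorem~\ref{t1}.
\end{remark}

By Theorem~\ref{t1}, $\phi_0$ remains strongly admissible for $p\leq 2$ if
$\sigma^2$ is known to lie in an interval $[\sigma_0^2,\sigma_1^2]$ with
$\sigma_1^2\geq(1+k)\sigma_0^2$. This threshold is exact.

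\begin{proposition}\label{sharp}
Fix $p\geq 1$ and $m\geq 1$, and let
$0<\sigma_0^2\leq\sigma_1^2<(1+k)\sigma_0^2$. There is a ball centered at $x$,
with a radius depending only on $s$, that has strictly larger coverage
probability and strictly smaller expected volume than $\phi_0$ at every
$(\mu,\sigma^2)\in\R^p\times[\sigma_0^2,\sigma_1^2]$.
\end{proposition}

We turn to $p\geq 3$. For $a\geq 0$, consider the positive-part James--Stein
estimator
$$
\delta_a(x,s)\;=\;\Big(1-\frac{as}{\|x\|^2}\Big)_+\,x,
$$
and let $\phi^{(a)}$ be the indicator of $\|\delta_a(x,s)-\mu\|^2<ks$. Then
$\phi^{(0)}=\phi_0$, and $\phi^{(a)}$ has the same volume as $\phi_0$ for every
sample. Set $\ell=m+2p+\sqrt{m+2p}$, and define $a_0=a_0(p,m,c)>0$ as the
solution of
\begin{equation}\label{a0}
\frac{\ell\sqrt{ak}}{\arsinh\sqrt{k/a}}
\;=\;(p-2)\Big(1+\frac k2-\frac32\sqrt{ak}\Big).
\end{equation}
There is exactly one solution, because the left-hand side increases from $0$
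to $\infty$ with $a$, while the right-hand side decreases and is positive at
$a=0$.

\begin{theorem}\label{t2}
Fix $p\geq 3$ and $m\geq 1$. For every $(\mu,\sigma^2)$, the coverage
probability of $\phi^{(a)}$ is strictly increasing in $a\in[0,a_0]$. In
particular,
$$
E_{\mu,\sigma^2}\big[\phi^{(a)}(x,s,\mu)\big]
\;>\;E_{\mu,\sigma^2}\big[\phi_0(x,s,\mu)\big]
$$
for all $(\mu,\sigma^2)\in\R^p\times(0,\infty)$ and all $0<a\leq a_0$, and
$\phi_0$ is inadmissible.
\end{theorem}

\begin{remark}
As $m\to\infty$ with $c$ fixed, $ma_0$ converges to the solution $A$ of
$$
\Big(\frac{\sqrt c+\sqrt{c+A}}{\sqrt A}\Big)^{p-2}e^{-\sqrt{Ac}}\;=\;1,
$$
which is a condition of the type found by \cite{HC82,HC84} for known
variance. We do not claim that $a_0$ is the largest constant that gives
domination. For example, $p=5$, $m=20$ and confidence level $0.95$ give
$a_0\approx 0.049$. The constant customary in point estimation,
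$(p-2)/(m+2)\approx 0.136$, is then not covered by the theorem.
\end{remark}

Part of the gain in coverage can be exchanged for a reduction in volume.

\begin{proposition}\label{both}
Fix $p\geq 3$, $m\geq 1$ and $0<a\leq a_0$. Consider the ball centered at
$\delta_a(x,s)$ whose squared radius is $(1-\epsilon)ks$ if $\|x\|^2\leq as$
and $ks$ otherwise. If $\epsilon>0$ is small enough, this ball has strictly
larger coverage probability and strictly smaller expected volume than
$\phi_0$ at every $(\mu,\sigma^2)\in\R^p\times(0,\infty)$.
\end{proposition}

Theorem~\ref{t1} and its regression counterpart rest on the next result. It
involves a distribution outside the model, under which $x$ and $s$ have
different scales. Write $\tilde E_{\mu,\tau^2}$ for the expectation when $x$
and $s$ are independent with
$$
x\sim N(\mu,\tau^2I_p)\qquad\text{and}\qquad s\sim\frac{\tau^2}{1+k}\,\chi^2_m.
$$

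\begin{proposition}\label{core}
Fix $p\in\{1,2\}$, $m\geq 1$ and $\tau^2>0$. Suppose that a confidence
procedure $\phi_1$ satisfies \eqref{t1.2} and
\begin{equation}\label{core.1}
\tilde E_{\mu,\tau^2}\big[\upsilon(\phi_1(x,s,\cdot))\big]
\;\leq\;
\tilde E_{\mu,\tau^2}\big[\upsilon(\phi_0(x,s,\cdot))\big]
\end{equation}
for all $\mu\in\R^p$. Then $\phi_1=\phi_0$ almost everywhere.
\end{proposition}

To obtain Theorem~\ref{t1}, write \eqref{t1.1} with $\mu'$ in place of $\mu$,
and average over $\mu'\sim N(\mu,k\tau^2(1+k)^{-1}I_p)$. This turns the law of
$x$ into $N(\mu,\tau^2I_p)$ and leaves that of $s$ unchanged, so that
\eqref{core.1} holds.

\subsection{The linear regression model}
\label{S2.2}

Now let $y\sim N(Z\beta,\sigma^2I_n)$, where $Z$ is a known $n\times d$ matrix
of rank $d<n$, and set $m=n-d$. Expectations are written as
$\E_{\beta,\sigma^2}$. The target is the vector $\beta_{(p)}$ of the first
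$p\leq d$ coefficients. Let $\hat\beta_{(p)}$ be its least-squares estimator,
let $\sigma^2S_{(p)}$ be the covariance matrix of $\hat\beta_{(p)}$, and let
$s$ be the residual sum of squares. Put
$$
x=S_{(p)}^{-1/2}\hat\beta_{(p)}\qquad\text{and}\qquad
\mu=S_{(p)}^{-1/2}\beta_{(p)}.
$$
A confidence procedure is now a measurable function $\varphi(y,\beta_{(p)})$
with values in $[0,1]$, and its volume is
$\upsilon(\varphi(y,\cdot))=\int\varphi(y,\beta_{(p)})\,d\beta_{(p)}$. The
standard procedure is $\varphi_0(y,\beta_{(p)})=\phi_0(x,s,\mu)$, and the
recentered one is $\varphi^{(a)}(y,\beta_{(p)})=\phi^{(a)}(x,s,\mu)$.

\begin{theorem}\label{t3}
The standard procedure $\varphi_0$ is strongly admissible if $p\leq 2$ and
inadmissible if $p\geq 3$. More precisely, the following holds.
\begin{enumerate}
\item[(i)] Let $p\in\{1,2\}$ and $\tau^2>0$. If a confidence procedure
$\varphi_1$ satisfies
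\begin{align}
\E_{\beta,\tau^2/(1+k)}\big[\upsilon(\varphi_1(y,\cdot))\big]
&\;\leq\;\E_{\beta,\tau^2/(1+k)}\big[\upsilon(\varphi_0(y,\cdot))\big],
\label{t3.1}\\
\E_{\beta,\tau^2}\big[\varphi_1(y,\beta_{(p)})\big]
&\;\geq\;\E_{\beta,\tau^2}\big[\varphi_0(y,\beta_{(p)})\big]
\label{t3.2}
\end{align}
for all $\beta\in\R^d$, then $\varphi_1=\varphi_0$ almost everywhere.
\item[(ii)] Let $p\geq 3$ and $0<a\leq a_0$. Then $\varphi^{(a)}$ has the same
volume as $\varphi_0$ for every $y$, and it has strictly larger coverage
probability at every $(\beta,\sigma^2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The pair $(x,s)$ follows the model of Section~\ref{S2.1}, and volumes in
terms of $\beta_{(p)}$ and of $\mu$ differ by a constant factor. Hence (ii)
follows from Theorem~\ref{t2}.

For (i), note that $x=Ay$ for a matrix $A$ whose rows are orthonormal and lie
in the column space of $Z$. Extend these rows to an orthonormal basis of that
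space, and then to one of $\R^n$. The coordinates of $y$ in this basis are
$(x,z,\zeta)\in\R^p\times\R^{d-p}\times\R^m$. They have covariance matrix
$\sigma^2I_n$ and mean $(\mu,\nu,0)$, where $\beta\mapsto(\mu,\nu)$ is a linear
bijection of $\R^d$, and $s=\|\zeta\|^2$. [If $d=p$, then $z$ and $\nu$ are
absent.] Regard $\varphi_1$ as a function of $(x,z,\zeta,\mu)$. Define
$\phi_1(x,s,\mu)$ as the average of $\varphi_1(x,z,\sqrt s\,\omega,\mu)$ over
independent $z\sim N(0,\tau^2I_{d-p})$ and $\omega$ uniform on the unit sphere
of $\R^m$. By Tonelli's theorem, $\phi_1$ is a confidence procedure in the
sense of Section~\ref{S2.1}.

Inequality \eqref{t3.2} with $\nu=0$ is \eqref{t1.2}. Next, average
\eqref{t3.1} over mean vectors
$$
(\mu',\nu')\;\sim\;N\Big((\mu,0),\,\frac{k\tau^2}{1+k}I_d\Big).
$$
Under the resulting mixture, $x$, $z$ and $\zeta$ are independent, with laws
$N(\mu,\tau^2I_p)$, $N(0,\tau^2I_{d-p})$ and $N(0,\tau^2(1+k)^{-1}I_m)$. The
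averaged inequality is therefore \eqref{core.1}, and Proposition~\ref{core}
gives $\phi_1=\phi_0$ almost everywhere. Finally, $\phi_0$ takes only the
values $0$ and $1$, and an average of a $[0,1]$-valued function equals $0$ or
$1$ only if the function has that value almost surely. Thus
$\varphi_1=\varphi_0$ almost everywhere.
\end{proof}

\begin{remark}
\cite{LK17} remove the nuisance coefficients by a conditional expectation
that depends on $\sigma^2$, and so they must allow procedures that depend on
$\sigma^2$. They point out that the unconditional statement is false for such
procedures. This obstacle does not arise above, because $z$ has the same
distribution in the coverage inequality and in the averaged volume
inequality. Propositions~\ref{sharp} and~\ref{both} carry over to the
regression model in the same way as Theorem~\ref{t2}.
\end{remark}

\section{Proof of Proposition~\ref{core}}
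\label{S3}

After rescaling, we may take $\tau=1$. Let $f$ be the $N(0,I_p)$-density and
let $g$ be the $\chi^2_m$-density. We use $w=\mu-x$ as a variable in place of
$\mu$, and we set
$$
T=\|w\|^2-ks,\qquad
dQ=f(w)g(s)\,dw\,ds\,dx,\qquad
\psi=(\phi_1-\phi_0)(x,s,x+w).
$$
Since $\phi_0$ is the indicator of $T<0$, we have
\begin{equation}\label{sign}
|\psi|\leq 1\qquad\text{and}\qquad
\psi\,(e^{T/2}-1)=|\psi|\,|e^{T/2}-1|.
\end{equation}
The reason for the factor $1+k$ is that the density of $s$ under
$\tilde E_{\mu,1}$ equals
\begin{equation}\label{tilt}
(1+k)^{m/2}e^{-ks/2}g(s)\;=\;C_0\,e^{T/2}f(w)g(s)
\end{equation}
for every $w$, where $C_0=(1+k)^{m/2}(2\pi)^{p/2}$.

We use one prior for the volume and another one for the coverage
probability. Let $q$ be a positive integrable function on $\R^p$, and let
$h=q*f$. Tonelli's theorem and \eqref{tilt} give, for $i=0,1$,
\begin{align*}
\int q(\mu)\,\tilde E_{\mu,1}\big[\upsilon(\phi_i(x,s,\cdot))\big]\,d\mu
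&\;=\;C_0\int h(x)\,e^{T/2}\,\phi_i(x,s,x+w)\,dQ,\\
\int h(\mu)\,E_{\mu,1}\big[\phi_i(x,s,\mu)\big]\,d\mu
&\;=\;\int h(x+w)\,\phi_i(x,s,x+w)\,dQ.
\end{align*}
These integrals are finite. For the first, this follows from \eqref{core.1},
whose right-hand side is a finite constant. The assumptions of the
proposition thus yield
$$
\int h(x)e^{T/2}\psi\,dQ\;\leq\;0\;\leq\;\int h(x+w)\psi\,dQ.
$$
Subtract the absolutely convergent integral $\int h(x)\psi\,dQ$ from the two
outer terms, and use \eqref{sign}. With $t=t(x,w)=|h(x+w)/h(x)-1|$, we obtain
\begin{equation}\label{H}
H\;:=\;\int h(x)\,|\psi|\,|e^{T/2}-1|\,dQ\;\leq\;\int h(x)\,t\,|\psi|\,dQ,
\end{equation}
and $H$ is finite.

The next step replaces the right-hand side of \eqref{H} by a quantity that is
quadratic in $t$ and does not involve $\phi_1$. Because $|\psi|\leq 1$,
\begin{equation}\label{split}
t\,|\psi|\;\leq\;\tfrac12|\psi|\,|e^{T/2}-1|
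\;+\;t\,1\{|e^{T/2}-1|<2t\}.
\end{equation}
Fix $x$ and $w\neq 0$, and let $s\sim\chi^2_m$. The density of $\sqrt{ks}$ is
bounded, by $K$ say. We also have
$$
|e^{T/2}-1|\geq\tfrac13\min\{|T|,1\}\qquad\text{and}\qquad
|T|\geq\|w\|\,\big|\,\|w\|-\sqrt{ks}\,\big|.
$$
If $6t\leq 1$, then the event in \eqref{split} forces $\sqrt{ks}$ to lie
within $6t/\|w\|$ of $\|w\|$, and so its probability is at most
$12Kt/\|w\|$. If $6t>1$, its probability is trivially at most $6t$. Inserting
\eqref{split} into \eqref{H} and integrating the last term over $s$, we get
$H\leq H/2+(6+12K)\,\mathcal D(h)$, where
$$
\mathcal D(h)\;=\;\iint\frac{(h(x+w)-h(x))^2}{h(x)}
\Big(1+\frac1{\|w\|}\Big)f(w)\,dw\,dx.
$$
Since $H$ is finite, this means that
\begin{equation}\label{key}
\int h(x)\,|\psi|\,|e^{T/2}-1|\,dQ\;\leq\;(12+24K)\,\mathcal D(h).
\end{equation}
The dimension enters only through the following lemma, which is proved in
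Appendix~\ref{AA}.

\begin{lemma}\label{priors}
If $p\in\{1,2\}$, there are positive integrable functions $q_j$ on $\R^p$ such
that $h_j=q_j*f$ satisfies $\mathcal D(h_j)\to 0$ and
$\inf_x\liminf_j h_j(x)>0$.
\end{lemma}

Apply \eqref{key} with $h=h_j$. Fatou's lemma gives
$\int|\psi|\,|e^{T/2}-1|\,dQ=0$. The measure $Q$ has a positive density and
$T\neq 0$ almost everywhere, so $\psi=0$ almost everywhere. This proves
Proposition~\ref{core}.\qed

\begin{remark}
Like the proofs of \cite{Jos69} and \cite{LK17}, this is a limiting Bayes
argument in the tradition of \cite{Bly51}. The use of slowly varying priors
with a small quadratic energy goes back to work on point estimation; see
\cite{BH82}. A weight that is exponential in $s$ already occurs in the loss
function of \cite{LK17}, and it is the reason why they condition on $s$.
Identity \eqref{tilt} interprets such a weight as a change of the variance.
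The accompanying change in the law of $x$ is undone by Gaussian mixing of the
mean, a device that \cite{LS48} used to construct least favorable
distributions for testing problems.
\end{remark}

\section{Proof of Theorem~\ref{t2}}
\label{S4}

We follow \cite{HC84} in differentiating with respect to $a$ along rays from
the origin. Their argument cannot simply be applied conditionally on $s$,
because the effective shrinkage constant $as$ is unbounded. Our lower bound
for the derivative is indeed negative for large $s$. The main task is to show
that this is outweighed by the smaller values of $s$, whatever the value of
$\mu$.

By scale equivariance we may take $\sigma=1$. Let $\theta=\|\mu\|$, and write
the coverage probability of $\phi^{(a)}$ as $P_1(a)+P_2(a)$, where the two
terms are the contributions of the events $ks>\theta^2$ and $ks<\theta^2$,
respectively.

Suppose first that $ks>\theta^2$. The open ball of radius $\sqrt{ks}$ around
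$\mu$ then contains the origin. It meets the ray in the direction of $x$ in
the points of norm less than some $L\in(0,\infty)$, where $L$ depends only on
$s$ and on that direction. Hence $\mu$ is covered if and only if
$\|x\|<(L+\sqrt{L^2+4as})/2$. This bound is strictly increasing in $a$, and
the event $ks>\theta^2$ has positive probability, so $P_1$ is strictly
increasing. If $\theta=0$, then $P_2=0$. It remains to show, for $\theta>0$,
that $P_2$ is non-decreasing on $[0,a_0]$.

\subsection{A formula for $P_2$}
\label{S4.1}

Let $\alpha$ be the angle between $x$ and $\mu$, and set
$$
r=\frac{\|x\|}{\sqrt s},\qquad
b=\frac{\theta\cos\alpha}{\sqrt s},\qquad
v=\frac{\theta^2\sin^2\alpha}{s},\qquad
\text{so that}\quad s=\frac{\theta^2}{b^2+v}.
$$
Then
$$
\|x-\mu\|^2=s\big(v+(r-b)^2\big),\qquad
\|\delta_a-\mu\|^2=s\big(v+((r-a/r)_+-b)^2\big).
$$
The condition $ks<\theta^2$ reads $b^2+v>k$. Therefore, this condition holds
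and $\mu$ is covered if and only if
$$
v<k,\qquad b>\gamma:=\sqrt{k-v},\qquad r_-<r<r_+,
$$
where $r_\pm$ is the positive solution of
\begin{equation}\label{rpm}
r_\pm-a/r_\pm\;=\;b\pm\gamma.
\end{equation}
The density of $(s,\alpha,r)$ is a constant multiple of
$$
s^{(m+p)/2-1}\,(\sin\alpha)^{p-2}\,r^{p-1}\,e^{-s(1+v+(r-b)^2)/2}.
$$
The point $(b,\sqrt v)$ has polar coordinates $(\theta/\sqrt s,\alpha)$, which
gives $ds\,d\alpha=s\,(b^2+v)^{-1}v^{-1/2}\,db\,dv$. Moreover,
$\sin^2\alpha=v/(b^2+v)$. With $M=m/2+p$, it follows that
\begin{equation}\label{P2}
P_2(a)\;=\;\frac{C_1}{\theta^{p}}\int_0^k v^{(p-3)/2}\int_\gamma^\infty s^M
\int_{r_-}^{r_+}r^{p-1}e^{-s(1+v+(r-b)^2)/2}\,dr\,db\,dv,
\end{equation}
where $C_1>0$ depends only on $p$ and $m$. From here on, $s$ stands for
$\theta^2/(b^2+v)$. Note that $a$ enters \eqref{P2} only through $r_\pm$.

\subsection{The derivative with respect to $a$}
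\label{S4.2}

Fix $v\in(0,k)$ and $a\in(0,a_0]$. By \eqref{rpm},
$\partial r_\pm/\partial a=r_\pm/(r_\pm^2+a)$. The innermost integral in
\eqref{P2} therefore has derivative $F_+-F_-$, where
$$
F_\pm=\frac{r_\pm^p}{r_\pm^2+a}\,e^{-sN_\pm/2}
\qquad\text{and}\qquad
N_\pm=1+v+(r_\pm-b)^2.
$$
Write $r_\pm=\sqrt a\,e^{u_\pm}$, so that
$2\sqrt a\sinh u_\pm=b\pm\gamma$ and $0<u_-<u_+$, and set $\Delta=u_+-u_-$.
Adding the two equations in \eqref{rpm} gives $r_++r_--2b=a/r_++a/r_-$, whence
$$
N_+-N_-\;=\;(r_+-r_-)\Big(\frac a{r_+}+\frac a{r_-}\Big)\;=\;2a\sinh\Delta.
$$
Since $\sinh$ is superadditive on $[0,\infty)$, we have
$\sinh\Delta\leq\sinh u_+-\sinh u_-\leq\sqrt{k/a}$. Since
$\sinh(\Delta)/\Delta$ is increasing, this entails
$$
a\sinh\Delta\;\leq\;\rho\,\Delta
\qquad\text{for}\qquad
\rho=\rho(a)=\frac{\sqrt{ak}}{\arsinh\sqrt{k/a}}.
$$
Consequently,
$$
\frac{F_+}{F_-}\;=\;e^{(p-2)\Delta}\,\frac{1+a/r_-^2}{1+a/r_+^2}\,
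e^{-as\sinh\Delta}\;\geq\;e^{\Delta(p-2-\rho s)},
$$
and the inequality $e^u\geq 1+u$ gives
\begin{equation}\label{flux}
F_+-F_-\;\geq\;F_-\,\Delta\,(p-2-\rho s).
\end{equation}

To integrate \eqref{flux} over $b$, we need a bound on the mean of $s$ under
the weight $s^MF_-\Delta$. Let
$$
B\;=\;B(a)\;=\;1+\frac k2-\frac32\sqrt{ak}.
$$
This is positive for $a\leq a_0$, by \eqref{a0}. The following lemma is proved
in Appendix~\ref{AB}. Its point is that the bound does not depend on $\theta$
or $v$.

\begin{lemma}\label{mean}
For $p\geq 3$, $\theta>0$, $v\in(0,k)$ and $a\in(0,a_0]$, we have
$$
\int_\gamma^\infty s^{M+1}F_-\Delta\,db
\;\leq\;\frac{\ell}{B}\int_\gamma^\infty s^MF_-\Delta\,db\;<\;\infty.
$$
\end{lemma}

Set $\kappa(a)=p-2-\ell\rho(a)/B(a)$. This function is strictly decreasing on
$(0,a_0]$, and \eqref{a0} says that $\kappa(a_0)=0$. Now let
$0\leq a_1<a_2\leq a_0$. For fixed $v$, the integrations over $a$ and $b$ may
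be interchanged, because $F_\pm\leq(b+\gamma+\sqrt{a_0})^{p-2}$ and
$s\leq\theta^2/b^2$. Combining \eqref{P2}, \eqref{flux} and Lemma~\ref{mean},
we obtain
\begin{equation}\label{gain}
\begin{split}
&P_2(a_2)-P_2(a_1)\\
&\qquad\geq\;\frac{C_1}{\theta^p}\int_0^kv^{(p-3)/2}\int_{a_1}^{a_2}\kappa(a)
\int_\gamma^\infty s^MF_-\Delta\,db\,da\,dv\;\geq\;0.
\end{split}
\end{equation}
This proves Theorem~\ref{t2}.\qed

\appendix

\section{Proof of Lemma~\ref{priors}}
\label{AA}

Write $\langle x\rangle=(1+\|x\|^2)^{1/2}$. For $j\geq 4$, let $\eta=1/j$ and
$R=e^{j^2}$, and define
$$
q_j(x)=\langle x\rangle^{-2\eta}\langle x/R\rangle^{-4},\qquad
\epsilon_j(x)=\frac{2\eta}{\langle x\rangle}+\frac{4}{R\,\langle x/R\rangle}.
$$
Then $q_j$ is integrable, $q_j\to 1$ pointwise, and
$\|\nabla\log q_j\|\leq\epsilon_j\leq 1$. Below, $C$ denotes finite positive
constants that do not depend on $j$, $x$ or $w$.

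For $u\in\R^p$, the gradient bound gives
$e^{-\|u\|}\leq q_j(x+u)/q_j(x)\leq e^{\|u\|}$. In particular,
$h_j\geq q_j/C$, which proves the claim about $\liminf_jh_j$. From
$\langle x\rangle\leq(1+\|u\|)\langle x+u\rangle$ we also get
$\epsilon_j(x+u)\leq e^{\|u\|}\epsilon_j(x)$. Hence
$\|\nabla q_j(x+u)\|\leq e^{2\|u\|}q_j(x)\epsilon_j(x)$, and the mean value
theorem shows that
\begin{align*}
|h_j(x+w)-h_j(x)|
&\;\leq\;\int|q_j(x+u+w)-q_j(x+u)|\,f(u)\,du\\
&\;\leq\;C\,\|w\|\,e^{2\|w\|}\,q_j(x)\,\epsilon_j(x).
\end{align*}
It follows that $\mathcal D(h_j)\leq C\int q_j\epsilon_j^2\,dx$. Finally,
$$
\int q_j\epsilon_j^2\,dx\;\leq\;
8\eta^2\int\langle x\rangle^{-2-2\eta}\,dx
\;+\;32R^{p-2-2\eta}\int\|u\|^{-2\eta}\langle u\rangle^{-6}\,du.
$$
For $p\in\{1,2\}$, the first integral on the right is at most $\pi/\eta$, and
the second is bounded uniformly in $\eta\leq 1/4$. Thus
$\mathcal D(h_j)\leq C(1/j+e^{-2j})\to 0$.\qed

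\section{Proof of Lemma~\ref{mean}}
\label{AB}

The integrals are finite, because $\Delta$ and $s$ are bounded and
$s^MF_-=O(b^{-m-p-2})$ as $b\to\infty$. Write
$$
F_-\Delta\;=\;G(b)\,e^{-Bs/2},\qquad
G(b)\;=\;\frac{r_-^p\,\Delta}{r_-^2+a}\cdot e^{-s(N_--B)/2}.
$$
We first show that both factors of $G$ are non-decreasing in
$b\in(\gamma,\infty)$.

For the first factor, use $u_-$ as the variable; it increases with $b$. From
$\sinh u_+=\sinh u_-+\gamma/\sqrt a$ we get
$$
\frac{d\Delta}{du_-}\;=\;\frac{\cosh u_-}{\cosh u_+}-1
\;\geq\;e^{-\Delta}-1\;\geq\;-\Delta.
$$
The logarithmic derivative of $r_-^p/(r_-^2+a)$ with respect to $u_-$ is at
least $p-2$. That of the first factor is therefore at least $p-3\geq 0$.

For the second factor, we must show that $(N_--B)/(b^2+v)$ is non-increasing
in $b$. This is equivalent to
\begin{equation}\label{W}
W\;:=\;N_--\frac{b^2+v}{2b}\,\frac{dN_-}{db}\;\geq\;B.
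\end{equation}
Let $t=a/r_-\in(0,\sqrt a)$ and $\vartheta=dr_-/db=a/(a+t^2)\in(1/2,1)$. Then
$b-r_-=\gamma-t$ and $(1-\vartheta)r_-=\vartheta t\leq\sqrt a/2$. Moreover,
$dN_-/db=2(1-\vartheta)(\gamma-t)$, so that
$$
W\;=\;1+v+(\gamma-t)^2-(1-\vartheta)(\gamma-t)\Big(b+\frac vb\Big).
$$
Recall that $v+\gamma^2=k$. If $t\geq\gamma$, then
$$
W\;\geq\;1+\vartheta\big(v+(\gamma-t)^2\big)\;\geq\;1+\vartheta(k-2\gamma t).
$$
If $t<\gamma$, then $(\gamma-t)v/b\leq v$ and
$(1-\vartheta)b=\vartheta t+(1-\vartheta)(\gamma-t)$, whence
$$
W\;\geq\;1+\vartheta\big(v+(\gamma-t)^2-t(\gamma-t)\big)
\;=\;1+\vartheta(k-3\gamma t+2t^2).
$$
In both cases $W\geq 1+\vartheta k-3\sqrt k\,\vartheta t\geq B$. This proves
\eqref{W}, and so $G$ is non-decreasing.

Put $s_*=\ell/B$. The lemma asserts that
$$
I\;:=\;\int_\gamma^\infty G(b)\,s^Me^{-Bs/2}(s_*-s)\,db\;\geq\;0.
$$
Recall that $s$ decreases to zero as $b$ increases. If $s\leq s_*$ for all
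$b>\gamma$, there is nothing to prove. Otherwise $s=s_*$ at some
$b_*>\gamma$. Then $G(b)(s_*-s)\geq G(b_*)(s_*-s)$ for all $b>\gamma$, and
$s_*-s<0$ for $0<b\leq\gamma$. Therefore
$$
I\;\geq\;G(b_*)\int_0^\infty s^Me^{-Bs/2}(s_*-s)\,db.
$$
Substitute $\xi=Bs/2$, and let $S=B\theta^2/(2v)$. Then
$b=\sqrt{v(S/\xi-1)}$, and the last integral is a positive multiple of
$$
\int_0^S\xi^{M-3/2}(S-\xi)^{-1/2}e^{-\xi}\,\Big(\frac\ell2-\xi\Big)\,d\xi.
$$
This is positive by Lemma~\ref{aux} with $\lambda=M-1/2$, for which
$2\lambda+1=m+2p$.\qed

\section{Proofs of Propositions~\ref{sharp} and~\ref{both}}
\label{AC}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $\Lambda(u)=(1+2u)^{-(m+p)/2}$. This is the mean of
$\exp(-u\chi^2_{m+p})$, and it is strictly decreasing in $u$. Choose $u_*$
with $\sigma_1^2/(1+k)<u_*<\sigma_0^2$, and set
$\eta(s)=e^{-s}-\Lambda(u_*)$, so that $|\eta|\leq 1$. For
$|\epsilon|\leq 1/2$, consider the ball centered at $x$ with squared radius
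$ks(1+\epsilon\eta(s))$. Its coverage probability and its expected volume do
not depend on $\mu$. By dominated convergence, both have derivatives in
$\epsilon$ that are jointly continuous in $(\epsilon,\sigma^2)$.

At $\epsilon=0$, the derivative of the coverage probability is a positive
multiple of $E_{\mu,\sigma^2}[\eta(s)s^{p/2}e^{-ks/(2\sigma^2)}]$, and hence of
$\Lambda(\sigma^2/(1+k))-\Lambda(u_*)$. The derivative of the expected volume
is a positive multiple of $E_{\mu,\sigma^2}[\eta(s)s^{p/2}]$, and hence of
$\Lambda(\sigma^2)-\Lambda(u_*)$. For $\sigma^2\in[\sigma_0^2,\sigma_1^2]$, the
first derivative is thus positive and the second is negative. By compactness,
every sufficiently small $\epsilon>0$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{both}]
The claim about the volume is clear. For the coverage probability, take
$\sigma=1$, and let $\Gamma(\theta)$ be the difference between the coverage
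probabilities of $\phi^{(a)}$ and $\phi_0$ at $\|\mu\|=\theta$. By
Theorem~\ref{t2}, $\Gamma$ is positive on $[0,\infty)$. It is continuous by
dominated convergence, because $\|\delta_a-\mu\|^2=ks$ has probability zero.

To bound $\Gamma(\theta)$ from below for large $\theta$, apply \eqref{gain}
with $a_1=a/4$ and $a_2=a/2$. On this range $\kappa$ is at least
$\kappa(a/2)>0$. Restrict the other two integrals to $v\in[k/4,k/2]$ and
$b\in[\theta,2\theta]$. For large $\theta$, we have there
\begin{gather*}
\tfrac15\leq s\leq 1,\qquad N_-\leq 1+k+a,\qquad
\tfrac12\theta\leq r_-<r_+\leq 3\theta,\\
\Delta\;\geq\;\frac{r_+-r_-}{r_+}\;\geq\;\frac{\gamma}{3\theta}
\;\geq\;\frac{\sqrt{k/2}}{3\theta}.
\end{gather*}
Hence $s^MF_-\Delta$ is at least a positive constant times $\theta^{p-3}$, and
we conclude that $\liminf_{\theta\to\infty}\theta^2\,\Gamma(\theta)>0$.

The radius is reduced only if $\delta_a=0$. The resulting loss of coverage is
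therefore at most the probability of the event
$(1-\epsilon)ks\leq\theta^2<ks$. For every $\epsilon$, this is at most the
probability that $s>\theta^2/k$, which is $o(\theta^{-2})$. So there is a
$\theta_1$, not depending on $\epsilon$, such that the loss is less than
$\Gamma(\theta)$ for $\theta>\theta_1$. Since $\log s$ has a bounded density,
the loss also tends to zero uniformly in $\theta$ as $\epsilon\to 0$. For small
$\epsilon$, it is thus less than the minimum of $\Gamma$ over $[0,\theta_1]$.
\end{proof}

\section{An auxiliary result}
\label{AD}

\begin{lemma}\label{aux}
Let $\lambda>0$ and $S>0$, and let $\xi$ have a density proportional to
$\xi^{\lambda-1}(S-\xi)^{-1/2}e^{-\xi}$ on $(0,S)$. Then the mean $J(S)$ of
$\xi$ satisfies
$$
2J(S)\;<\;2\lambda+1+\sqrt{2\lambda+1}.
$$
\end{lemma}

\begin{proof}
Clearly $0<J(S)<S$. The laws of $\xi/S$ form an exponential family on $(0,1)$
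with natural parameter $-S$. Hence $J$ is smooth, and
$SJ'=J-\Var(\xi)$. Next, the derivative of
$\xi^\lambda(S-\xi)^{1/2}e^{-\xi}$ integrates to zero over $(0,S)$. This says
that $(\lambda-\xi)(S-\xi)-\xi/2$ has mean zero, that is,
$\Var(\xi)=J/2+(J-\lambda)(S-J)$. Together, these identities give
\begin{equation}\label{ode}
SJ'\;=\;J/2-(J-\lambda)(S-J).
\end{equation}

Let $D=(1+\sqrt{2\lambda+1})/2$, and note that $D^2>(\lambda+D)/2$. We must
show that $J<\lambda+D$. Suppose otherwise. Let $S_1$ be the smallest point
with $J(S_1)=\lambda+D$, and let $S_0$ be the largest point below $S_1$ with
$J(S_0)=\lambda$. On $[S_0,S_1]$ we have $J\geq\lambda$, so that \eqref{ode}
gives $J'<1/2$. Thus $S_1>S_0+2D>\lambda+2D$, which means that
$S_1-J(S_1)>D$. Using \eqref{ode} once more, we find
$$
S_1J'(S_1)\;<\;(\lambda+D)/2-D^2\;<\;0.
$$
But the choice of $S_1$ entails $J'(S_1)\geq 0$, a contradiction.
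\end{proof}

\end{document}
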